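\documentclass[preprint,aps,prd,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\sS}{\mathsf S}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\finish}{\hfill$\square$\medskip}

\begin{document}

\title{Hawking radiation and spontaneous excitation of atoms\\
at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Without expanding in the coupling, we study a small two-level atom held
static outside a 1+1 or 3+1 dimensional Schwarzschild black hole and
interacting with a massless scalar field. We prove that it forgets its
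initial state for every nonzero coupling, level spacing and radius. In the
Hartle-Hawking vacuum it reaches equilibrium at the Hawking temperature,
with an excitation probability strictly above the perturbative value. In
the Unruh vacuum it reaches a unique steady state, whose excitation
probability has a positive lower bound independent of the coupling. The
populations predicted by the known second-order rates are recovered as the
coupling tends to zero. The proof also gives return to equilibrium for the
spin-boson model with no smallness condition on either the coupling or the
tunneling amplitude.
\end{abstract}

\maketitle

\paragraph{Introduction.}
The thermal emission of black holes has been derived from mode mixing in
gravitational collapse~\cite{Hawking}, from Euclidean
methods~\cite{GH}, and from the short-distance behavior of correlations at
the horizon~\cite{FH,Gralla}. One can also ask what it does to an atom.
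Yu and Zhou~\cite{YZ} answered this in 1+1 dimensions with the formalism of
Dalibard, Dupont-Roc and Cohen-Tannoudji (DDC)~\cite{DDC,AM}, which divides
the rate of change of the atomic energy between vacuum fluctuations and
radiation reaction. They found that, to second order in the coupling, a
static atom is excited at a thermal rate in the Hartle-Hawking vacuum and at
half that rate in the Unruh vacuum. Rates have since been obtained in 3+1
dimensions~\cite{YZ4,HLO} and during collapse~\cite{JL}, and the late-time
state has been found from weak-coupling master
equations~\cite{YuZhang,JM,KB}.

Whether the exact dynamics drives the atom to a state fixed by the field
alone is, on the other hand, a basic question about open quantum systems.
For a thermal Bose field, return to equilibrium has been proved at
sufficiently small coupling~\cite{JP,BFS,DJ}, and De Bi\`evre and
Merkli~\cite{DM} applied this to accelerated atoms. Convergence to a
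nonequilibrium steady state is also known at small
coupling~\cite{MMS,DK}. K\"onenberg, Merkli and Song~\cite{KMS} allow any
coupling in a thermal bath, but require the tunneling amplitude, here the
level spacing, to be small enough. M\o ller~\cite{Moller} lists mixing of
the fully coupled system among the open problems, and the result in the
recent review~\cite{Mini} is again for small coupling. The restriction is
not obviously technical: at zero temperature a strongly coupled Ohmic bath
localizes a two-level system~\cite{Leggett,SD}.

In this paper we remove both smallness conditions, in and out of
equilibrium. We show that the atom relaxes to a unique excited state in the
Hartle-Hawking and Unruh vacua, in 1+1 and 3+1 dimensions, and also after
the collapse of a shell in 1+1 dimensions. To our knowledge such a statement
was not available even for a thermal bath in flat space. The main point is
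that, when every frequency is populated, an observable that retains
information forever must commute with both the incoming and the outgoing
field, and these two together determine the atom. Asymptotic fields and
their use in relaxation problems go back to Refs.~\cite{HK,Robinson,KM}, and
the tail algebra used below is familiar from Ref.~\cite{Arveson}. For
\emph{classical} systems, return to equilibrium at all couplings was proved
by Jak\v si\'c and Pillet~\cite{JPcl}.

\paragraph{Formalism.}
The exterior of the black hole has the metric
\beq
ds^2=\Big(1-\frac{2M}{r}\Big)(dt^2-dx^2)-r^2d\Omega^2\;,\qquad
x=r+2M\ln\Big(\frac r{2M}-1\Big)\;,
\eeq
with the angular term absent in 1+1 dimensions. We work in Killing time and
put $\beta=8\pi M$ and $n(\omega)=(e^{\beta\omega}-1)^{-1}$. The field has
``up'' modes, which leave the past horizon, and ``in'' modes, which come
from past null infinity. Both vacua of interest are stationary Gaussian
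states. The Hartle-Hawking vacuum gives occupation $n(\omega)$ to both
families, and the Unruh vacuum to the up modes
only~\cite{HH,Unruh,Candelas}.

Consider an atom with proper level spacing $\omega_0>0$ at a fixed point $y$
of radius $R>2M$. Its Hamiltonian and its interaction with the field are
\beq
H_A=\frac\Delta2\,\sigma_z\;,\qquad H_I(t)=\lambda\,\sigma_x B(t)\;,\qquad
\Delta=\omega_0\sqrt{1-\frac{2M}R}\;.
\eeq
Thus $\beta\Delta$ is $\omega_0$ divided by the local Tolman temperature.
The coupling $\lambda$ is any nonzero real number.

For $B(t)$ to be an operator, the atom must have a size. Write the field
equation as $(\partial_t^2+K)\psi=0$. In 1+1 dimensions $\psi=\phi$ and
$K=-\partial_x^2$. In 3+1 dimensions $\psi=r\phi$ and
\beq
K=-\partial_x^2+\Big(1-\frac{2M}r\Big)
\Big(-\frac{\nabla^2_{S^2}}{r^2}+\frac{2M}{r^3}\Big)
\quad\text{on }L^2(dx\,d\Omega)\;.
\eeq
We take the profile
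\beq
\Lambda=F(\sqrt K)\,\delta_y\;,\qquad
F(\omega)=\Big[\frac{6(\epsilon\omega-\sin\epsilon\omega)}
{(\epsilon\omega)^3}\Big]^p\;,
\eeq
with any $\epsilon>0$ and any integer $p\ge5$. The form factor $F$ lies
between two positive multiples of $(1+\omega^2)^{-p}$, and $F(0)=1$. It is
the Fourier transform of a multiple of the $p$-fold convolution of
$(1-|t|/\epsilon)_+^2$. By finite propagation speed, $\Lambda$ is therefore
supported within optical distance $p\epsilon$ of $y$. We set
\beq
B(t)=\int\Lambda\,\partial_t\phi\;dx\quad(1+1)\;,\qquad
B(t)=\frac1R\int\Lambda\,\psi\;dx\,d\Omega\quad(3+1)\;.
\eeq
The time derivative removes the infrared divergence of the two-dimensional
field, as in Ref.~\cite{JL}. For $\epsilon\to0$ it gives the second-order
rates of Ref.~\cite{YZ}, whose coupling is $\mu=2\lambda$.

The statistical functions of the field are
\beq
\langle B(t)B(0)\rangle=\int\frac{d\omega}{2\pi}\,S(\omega)e^{-i\omega t}\;,
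\qquad \chi(t)=i[B(t),B(0)]\;,
\eeq
and we define
\beq
\Sigma(\omega)=S(\omega)+S(-\omega)\;,\qquad
J(\omega)=S(\omega)-S(-\omega)=2\int_0^\infty\chi(t)\sin\omega t\,dt\;.
\eeq
For $\omega>0$ the mode expansion gives $J=J_{\rm up}+J_{\rm in}$ and
\beq
S(-\omega)=n(\omega)J(\omega)\quad\text{(Hartle-Hawking)}\;,\qquad
S(-\omega)=n(\omega)J_{\rm up}(\omega)\quad\text{(Unruh)}\;.
\label{spectra}
\eeq
In 1+1 dimensions $J_{\rm up}=J_{\rm in}=\omega F^2/2$. In 3+1 dimensions
\beq
J_{\rm up/in}(\omega)=\frac{F(\omega)^2}{8\pi\omega R^2}
\sum_l(2l+1)\,\big|\psi^{\rm up/in}_{\omega l}(R)\big|^2\;,
\label{modesum}
\eeq
where the radial modes have unit incident amplitude. The relaxation proofs
use the geometry only through the following properties.

\head{Lemma 1.} {\it In both dimensions and both vacua:

{\rm(i)} $S>0$ almost everywhere, $(1+\omega^2)S$ and $\chi$ are integrable,
and $J(\omega)>0$ for $\omega>0$.

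{\rm(ii)} For some integer $m$, $\Sigma\ge c(1+\omega^2)^{-m}$ with $c>0$,
and $|\chi^{(j)}(t)|\le C(1+|t|)^{-2}$ for $0\le j\le m$.

{\rm(iii)} $\omega S(\omega)$ is bounded and continuous, and vanishes only
at $\omega=0$.}

\medskip\noindent{\it Proof.}
Take $m=2p+1$. In 1+1 dimensions $J=\omega F^2$, so $\chi$ is of class $C^m$
with compact support, and the claims follow from Eq.~(\ref{spectra}).

In 3+1 dimensions we use Price's law in the form of Theorem 1.1 of
Ref.~\cite{DSS}. It implies that a solution of $(\partial_t^2+K)\psi=0$ with
compactly supported data in $H^6\times H^4$ is $O(|t|^{-3})$ in $L^2$ on
compact sets. By elliptic regularity $\delta_y\in(K+1)L^2$, so $\Lambda$ lies
in the domain of $K^{p-1}$, and $K^b\Lambda\in H^{2(p-1-b)}$ has compact
support. Now
\beq
\chi(t)=R^{-2}\langle\Lambda,K^{-1/2}\sin(t\sqrt K)\Lambda\rangle\;.
\eeq
Its derivative of order $2(a+b)$ or $2(a+b)+1$ is, up to a constant, the
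pairing of $K^a\Lambda$ with the solution having data $(0,K^b\Lambda)$ or
$(K^b\Lambda,0)$. We may take $a\le p-1$ and $b\le p-4$. Hence
$\chi^{(j)}=O((1+|t|)^{-3})$ for $j\le4p-9$, and $4p-9\ge m$. It follows that
$J$ is continuous, $J=O(\omega)$ at zero and $J=O(\omega^{-m})$ at infinity.
Since $S(\pm\omega)\le(1+1/\beta\omega)J(\omega)$ for $\omega>0$, this gives
all the upper bounds, and continuity of $\omega S$ at zero.

The same decay estimate applies to the profile $\nabla^2_{S^2}\Lambda\in
H^6$. So the series (\ref{modesum}) with an extra factor $l^2(l+1)^2$ is
bounded almost everywhere, and then everywhere, because its terms are
continuous and nonnegative. Thus (\ref{modesum}) converges uniformly, and
$J_{\rm up}$ and $J_{\rm in}$ are continuous for $\omega>0$.

For the lower bounds we keep only $l=0$. The potential $V$ is positive, with
$\int(1+|x|)V\,dx<\infty$. The Jost solutions $j_\pm\sim e^{\pm i\omega x}$
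($x\to\pm\infty$) and their Wronskian $w$ are then continuous for real
$\omega$~\cite{DT}, and $|\psi^{\rm up}_{\omega0}|=2\omega|j_+/w|$. This
tends to $1$ as $\omega\to\infty$. For $\omega>0$, flux conservation prevents
$j_+$ and $w$ from vanishing. At $\omega=0$, $j_-=r/2M$ is increasing while
$j_+\ge1$ is decreasing, so again $j_+$ and $w$ are nonzero. Therefore
$|\psi^{\rm up}_{\omega0}(R)|^2\ge c\,\omega^2/(1+\omega^2)$. This gives
$J_{\rm up}>0$ and
$\Sigma\ge J_{\rm up}\coth(\beta\omega/2)\ge c'(1+\omega^2)^{-2p-1/2}$.
\finish

We now set up the exact dynamics. The Gaussian field $B(t)$ can be realized
on the Fock space over $L^2(\mathbb R,d\omega)$, with vacuum $\Omega$, as
\beq
B(t)=\Phi(g_t)\;,\qquad \Phi(h)=a(h)+a^\dagger(h)\;,\qquad
g=\sqrt{S/2\pi}\;,\qquad h_t=e^{i\omega t}h\;.
\eeq
Here $[\Phi(h),\Phi(h')]=2i\im\langle h,h'\rangle$, and
$\im\langle g_t,g_s\rangle=-\chi(t-s)/2$. Let $W(h)=e^{i\Phi(h)}$, and let
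$\cD$ consist of the vectors $\int k(s)g_s\,ds$ with real $k\in C_c^\infty$.
Let $\cN$ be the von Neumann algebra generated by $W(h)$, $h\in\cD$, and
$\cN_a$ the subalgebra obtained by requiring $k$ to be supported in
$(a,\infty)$. Including the atom gives
\beq
\cM=M_2(\mathbb C)\otimes\cN\;,\qquad \cM_a=M_2(\mathbb C)\otimes\cN_a\;.
\eeq
Any density matrix on the Hilbert space of the atom and the full field, in
the chosen vacuum representation, defines a normal state on $\cM$. The atom
and the field may be entangled in it. By (i), $\cN$ is an Araki-Woods algebra
with strictly positive density $S(-\omega)/J(\omega)$. It is therefore a
factor, and $\Omega$ is separating for $\cN$, or equivalently cyclic for the
commutant $\cN'$~\cite{AW}.

Let $U(t,s)$ be the propagator of $H_A+H_I(t)$. Without $H_A$ it equals, up
to a phase, $\sum_\pm\Pi_\pm\otimes W(\mp\lambda\int_s^tg_r\,dr)$, where
$\Pi_\pm=(1\pm\sigma_x)/2$. The Dyson series in $H_A$ converges in norm for
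every $\lambda$, and the Weyl relations bring it to the form
\beq
U(t,s)=\int O_\gamma\otimes W(h_\gamma)\;d\mathfrak m(\gamma)\;.
\label{paths}
\eeq
Here $\gamma$ labels histories of $\sigma_x=\pm1$, $\mathfrak m$ is a finite
measure, $\|O_\gamma\|\le1$, and $h_\gamma$ is a real integral of the $g_r$
between $s$ and $t$. In particular $U(t,s)\in\cM_{\min(s,t)}$. The series
preserves the domain of the number operator and, since $\omega g\in L^2$,
that of $d\Gamma(|\omega|)$. This justifies the differentiations below.

The free evolution $\alpha^0_t$ is generated by $L_0=d\Gamma(\omega)$. The
Heisenberg evolution is
\beq
\alpha_t(A)=U(t,0)^\dagger\alpha_t^0(A)\,U(t,0)=e^{iLt}Ae^{-iLt}\;,\qquad
L=L_0+H_A+\lambda\sigma_xB(0)\;.
\eeq
It satisfies $\alpha_t(\cM_0)\subset\cM_0$ for $t\ge0$ and
$\alpha_a(\cM_0)=\cM_a$ for $a\le0$. With $\sigma_j(t)=\alpha_t(\sigma_j)$,
the Heisenberg equations give
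\beq
\dot\sigma_x=-\Delta\sigma_y\;,\qquad
\dot\sigma_y=\Delta\sigma_x-2\lambda\sigma_zB^H\;,\qquad
B^H(t)=B(t)-\lambda\int_0^t\chi(t-s)\sigma_x(s)\,ds\;.
\label{heis}
\eeq
The two terms of $B^H$ are the free and source fields of DDC.

\paragraph{Relaxation of the atom.}
Let $\fB$ be the norm closure of $\bigcup_{a\le0}\cM_a$. Let
$\fA\subset\fB$ be the $C^*$-algebra generated by $\alpha_s(O\otimes W(h))$,
with $s$ real, $O$ a $2\times2$ matrix and $h\in\cD$. It contains every
product of atomic observables at different times.

Call a state $\varrho$ on $\cM_0$ \emph{steady} if it is normal and
$\varrho\circ\alpha_t=\varrho$ for $t\ge0$. The formula
$\varrho\circ\alpha_{-a}$ extends such a state to a normal state on each
$\cM_a$, $a\le0$, and hence to an invariant state on $\fB$. We do not assume
that it is faithful or normal on $\cM$.

\head{Theorem 1.} {\it Assume {\rm(i)}, $\lambda\ne0$ and $\Delta>0$. If a
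steady state $\varrho$ exists, then for all $A\in\fA$
\beq
\alpha_t(A)\longrightarrow\varrho(A)\,1\qquad(t\to\infty)
\label{relax}
\eeq
in the $\sigma$-weak topology, that is, in every normal state. In particular
the steady state is unique.}

\medskip\noindent{\it Proof.}
{\it Step 1: incoming and outgoing fields.}
For real $f\in L^1(\mathbb R)$ define the time-ordered exponential
\beq
\sS[f]={\rm T}\exp\Big(-i\int f(s)\,\sigma_x(s)\,ds\Big)\in\fB\;,\qquad
\|\sS[f]-\sS[f']\|\le\|f-f'\|_1\;.
\eeq
For $h=\int k(s)g_s\,ds\in\cD$ put $W_t(h)=U(t,0)^\dagger W(h)U(t,0)$. The
canonical commutation relations give
\beq
\frac{d}{dt}W_t(h)=-if_h(t)\,\sigma_x(t)\,W_t(h)\;,\qquad
f_h=-\lambda\,\chi*k\in L^1\;.
\eeq
So $W_t(h)$ has norm limits $W_\pm(h)\in\fB$ as $t\to\pm\infty$. They obey
the Weyl relations, as well as $\alpha_t(W_\pm(h))=W_\pm(h_t)$ and
\beq
W_+(h)=\sS[f_h]\,W_-(h)\;,\qquad
W(h)=\sS[f_h1_{(-\infty,0)}]\,W_-(h)\;.
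\label{inout}
\eeq
Since $f_{h_t}(s)=f_h(s-t)$, we also have
\beq
\|W_-(h_t)-W(h_t)\|\to0\;,\qquad \|W_+(h_{-t})-W(h_{-t})\|\to0
\qquad(t\to+\infty)\;.
\label{far}
\eeq

{\it Step 2: late-time limits commute with the outgoing field.}
Define
\beq
\cT=\{W_+(h):h\in\cD\}'\;\cap\;\bigcap_t\alpha_t(\cM_0)\;.
\eeq
This is a von Neumann subalgebra of $\cM_0$, invariant under all $\alpha_t$.
It suffices to prove (\ref{relax}) for a polynomial $A$ in the generators of
$\fA$. Such an $A$ lies in some $\cM_a$, so every $\sigma$-weak limit point
of $\alpha_t(A)$ lies in $\bigcap_t\alpha_t(\cM_0)$. By the Riemann-Lebesgue
lemma,
\beq
\|[O\otimes W(h'),W(h_t)]\|\le2\|O\|\,|\langle h',h_t\rangle|\to0
\qquad(|t|\to\infty)\;.
\label{RL}
\eeq
With (\ref{far}) and the covariance of $W_+$, this gives
$\|[\alpha_t(A),W_+(h)]\|=\|[A,W_+(h_{-t})]\|\to0$. All the limit points
therefore lie in $\cT$.

Now fix any $Y\in\cT$, and let $Z\in\cT$ be a $\sigma$-weak limit point of
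$\alpha_{-t}(Y)$ as $t\to+\infty$. In Steps 3--5 we show that $Z$ is a
scalar. Let $(\pi,\xi)$ be the GNS representation of $(\fB,\varrho)$. It is
normal on each $\cM_a$, because the functionals
$\varrho(X^\dagger\,\cdot\,X)$ with $X\in\bigcup_b\cM_b$ are normal there.

{\it Step 3: the incoming field.}
We claim that $[Y,W(h_t)]\to0$ strongly. Given $\eta>0$, choose $X'\in\cN'$
with $\|(W(h)-X')\Omega\|<\eta$. As $\Omega$ is invariant, $W(h_t)\Omega$ is
within $\eta$ of $\alpha^0_t(X')\Omega$ for all $t$, and
$\alpha^0_t(X')\in\cN'$. Let $\Psi$ be a unit atomic vector times $\Omega$.
Let $Y_1$ be a finite sum of operators $O\otimes W(h')$ with
$\|Y_1\|\le\|Y\|$. Then
\beq
\|[Y,W(h_t)]\Psi\|\le\|[Y_1,W(h_t)]\|+(1+\|X'\|)\,\|(Y-Y_1)\Psi\|
+2\eta\|Y\|\;.
\eeq
The first term tends to zero by (\ref{RL}), and Kaplansky's density theorem
makes the second as small as we wish. The commutators are uniformly bounded
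and commute with $\cN'$, so convergence on these $\Psi$ proves the claim.

For large $t$ the commutator lies in $\cM_0$, where $\varrho$ is normal.
Invariance of $\varrho$ and (\ref{far}) now give
\beq
\|\pi([\alpha_{-t}(Y),W_-(h)])\xi\|=\|\pi([Y,W_-(h_t)])\xi\|\to0\;.
\eeq
Passing to the limit point, $\pi([Z,W_-(h)])\xi=0$ for all $h\in\cD$.

{\it Step 4: the two fields determine the atom.}
The linear space
\beq
\cG=\{X\in\fB:\ \pi([Z,X])\xi=0\}
\eeq
is norm closed, and its intersection with each $\cM_a$ is $\sigma$-weakly
closed. By Step 3, and because $Z$ commutes with $W_+$, it contains all
products $W_+(h')W_-(h'')$. By (\ref{inout}) and the Weyl relations it
contains $\sS[f_{h'}]W_-(h)$ for all $h,h'\in\cD$.

The $f_{h'}$ are dense among the real $L^1$ functions of zero integral.
Indeed, a bounded function annihilating them annihilates all translates of
$\chi$. By Wiener's theorem~\cite{Rudin} its Fourier transform is supported
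in the zero set of $J$, which is $\{0\}$. It is then a bounded polynomial,
hence constant, and the Hahn-Banach theorem gives the density. So
$\sS[f]W_-(h)\in\cG$ whenever $\int f=0$.

Choose $f=f_h1_{(-\infty,0)}+f_1$, with $f_1$ supported in $[0,\infty)$. Put
$\theta=\int_{-\infty}^0f_h$. By (\ref{inout}),
\beq
\sS[f_1]\,W(h)\in\cG\qquad\text{whenever}\quad\textstyle\int f_1=-\theta\;.
\eeq
Since $\sigma_x(t)$ is Lipschitz in norm, we may let $f_1$ tend to a sequence
of delta pulses, with $\sS[f_1]$ converging in norm. Writing
$E(\vartheta,s,\delta)=e^{i\vartheta\sigma_x(s+\delta)}
e^{-i\vartheta\sigma_x(s)}$, we obtain
\beq
E(\vartheta_2,s,\delta_2)\,E(\vartheta_1,0,\delta_1)\,
e^{i\theta\sigma_x}\,W(h)\in\cG\qquad(0\le\delta_1\le s,\ \delta_2\ge0)\;.
\eeq
For $\vartheta=0$ we have $E=1$. Also, by (\ref{heis}),
\beq
\frac{E(\vartheta,s,\delta)-1}{\delta}\longrightarrow
-i\Delta\sin\vartheta\;\sigma_y(s)\,e^{-i\vartheta\sigma_x(s)}
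\qquad(\delta\downarrow0)
\eeq
boundedly and strongly. As $\vartheta$ varies, these limits span
$\sigma_y(s)$ and $\sigma_z(s)$. Let $\delta_1$, then $\delta_2$, then $s$
tend to zero. We find $O_2O_1e^{i\theta\sigma_x}W(h)\in\cG$ for
$O_1,O_2\in\{1,\sigma_y,\sigma_z\}$. The products $O_2O_1$ span all
$2\times2$ matrices, so $\cG$ contains every $O\otimes W(h)$. Hence it
contains every $\cM_a$, and $\cG=\fB$.

Finally, $[Z,X]X_1=[Z,XX_1]-X[Z,X_1]$, and $\xi$ is cyclic. Therefore
$\pi([Z,X])=0$ for all $X\in\fB$.

{\it Step 5: $Z$ is a scalar.}
The ideal $\ker\pi$ is invariant under $\alpha_t$. It is also invariant under
$\alpha^0_t$, because $U(t,0)\in\fB$. By normality,
$\ker\pi\cap\cM_0=z\cM_0$ for a central projection $z$ of $\cM_0$, and
$z\in1\otimes\cN_0$. For $t\ge0$ we have $\alpha_t^0(z)\in\ker\pi\cap\cM_0$,
so $\alpha^0_t(z)\le z$. These two projections have the same vacuum
expectation, so $z\Omega$ is invariant under $e^{iL_0t}$. The only such
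vectors are multiples of $\Omega$, which is separating. Thus $z$ is $0$ or
$1$, and $\pi\neq0$ forces $z=0$.

By invariance, $\pi$ is faithful on every $\cM_a$. Step 4 then shows that $Z$
commutes with every $\cM_a$, and so with the factor $\cM$. Hence
$Z=\varrho(Z)1=\varrho(Y)1$. As this holds for every limit point,
\beq
\alpha_{-t}(Y)\longrightarrow\varrho(Y)\,1\qquad(t\to+\infty,\ Y\in\cT)\;.
\label{back}
\eeq

{\it Step 6: conclusion.}
The support projection of $\varrho$ in $\cT$ is invariant, so by (\ref{back})
it equals $1$. Thus $\varrho$ is faithful on $\cT$. Let $Y$ be the limit of
$\alpha_{t_i}(A)$ along a net $t_i\to\infty$. By Step 2, $Y\in\cT$. Moreover
$\varrho(Y)=\varrho(A)$, and by (\ref{back})
\beq
\varrho(Y^\dagger Y)=\lim_i\varrho\big(Y^\dagger\alpha_{t_i}(A)\big)
=\lim_i\varrho\big(\alpha_{-t_i}(Y^\dagger)A\big)=|\varrho(A)|^2\;.
\eeq
So $Y$ has zero variance in a faithful state, and $Y=\varrho(A)1$. Bounded
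sets are relatively compact in the $\sigma$-weak topology, so (\ref{relax})
follows. Uniqueness holds because $\fA\cap\cM_0$ is $\sigma$-weakly dense in
$\cM_0$.
\finish

Hawking radiation is used in an essential way in Step 3, which needs $\Omega$
to be separating for $\cN$. In the Boulware vacuum $S$ vanishes at negative
frequencies and the argument does not apply, as one expects from localization
at zero temperature.

\paragraph{Spontaneous excitation of atoms.}
It remains to find steady states and to determine how excited they are. From
now on $\Psi=|-\rangle\otimes\Omega$, where $|-\rangle$ is the atomic ground
state. The parity, $\sigma_z$ times $(-1)^{\text{particle number}}$, is
conserved. Applying (\ref{relax}) in the state $\Psi$ therefore gives
$\varrho(\sigma_x)=\varrho(\sigma_y)=0$. The final density matrix of the atom
is diagonal, with excitation probability $P=[1+\varrho(\sigma_z)]/2$.

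By Bochner's theorem the exact atomic correlation function is
\beq
G(t)=\varrho\big(\sigma_x(t)\sigma_x(0)\big)
=\int e^{i\omega t}\,\nu(d\omega)
\eeq
for a probability measure $\nu$. Positive $\omega$ corresponds to emission
and negative $\omega$ to absorption. The equation
$\dot\sigma_x=-\Delta\sigma_y$ yields the sum rules
\beq
\int\omega\,d\nu=\Delta(2P-1)\;,\qquad\int\omega^2\,d\nu=\Delta^2\;.
\label{sum}
\eeq

We begin with the Hartle-Hawking vacuum, where
$S(-\omega)=e^{-\beta\omega}S(\omega)$. For a finite-level system coupled
linearly to a thermal Bose field with $(1+\omega^2)S$ integrable, the
interacting dynamics has a faithful normal $\beta$-KMS state $\varrho_\beta$
on $\cM$, at every coupling~\cite{BFS,DJ,DJP}. Its restriction to $\cM_0$ is
steady.

\head{Theorem 2.} {\it In the Hartle-Hawking vacuum, for every $\lambda\ne0$,
the expectation of any $A\in\cM$ in any normal initial state tends to
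$\varrho_\beta(A)$. Moreover,
\beq
\frac1{e^{\beta\Delta}+1}<P<\frac12\;.
\label{HHbound}
\eeq}

\noindent{\it Proof.}
Theorem 1 gives the convergence for $A\in\fA$. In a state dominated by
$C\varrho_\beta$, the expectation of $\alpha_t(X)$ is bounded by
$[C\varrho_\beta(X^\dagger X)]^{1/2}$ for all $t$. Such states are norm dense
in the normal states because $\varrho_\beta$ is faithful, and $\fA$ is
strongly dense in $\cM$. The convergence therefore extends to $\cM$.

The KMS condition reads $\nu(d\omega)=e^{-\beta\omega}\nu(-d\omega)$. With
(\ref{sum}) it gives
\beq
\Delta(1-2P)=\int|\omega|\tanh\frac{\beta|\omega|}2\;d\nu>0\;.
\eeq
The expansion $z\tanh z=\sum_{k\ge0}2z^2/[z^2+(k+\frac12)^2\pi^2]$ shows that
the integrand is strictly concave in $\omega^2$. By Jensen's inequality and
(\ref{sum}), the integral is at most $\Delta\tanh(\beta\Delta/2)$. Equality
would put all of $\nu$ at $\pm\Delta$. This is impossible, because $G(t)\to0$
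by (\ref{relax}).
\finish

The atom and field thus equilibrate at exactly the Hawking temperature,
whatever the coupling. The Gibbs population found in perturbation theory is a
strict lower bound. The convergence proof used only (i) and the KMS property,
and it is unchanged if a bias proportional to $\sigma_x$ is added to $H_A$.
It therefore establishes return to equilibrium for every spin-boson model
obeying (i) with $\lambda\Delta\neq0$, at any positive temperature.

We turn to the Unruh vacuum. There is now no equilibrium state to start from,
and the steady state has to be constructed. This is why we required normality
only on $\cM_0$, which describes the atom and the field it has yet to meet.

\head{Theorem 3.} {\it Under {\rm(i)} and {\rm(ii)} a steady state exists.
Hence in the Unruh vacuum, for every $\lambda\neq0$, the state of the atom
and all its multi-time correlation functions converge to limits independent
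of the normal initial state.}

\medskip\noindent{\it Proof.}
We first split the field in the remote past into a part that commutes with
$\cN_0$ and a small remainder. Fix a smooth real function $\kappa(r)$ equal
to $0$ for $r\le-1$ and to $1$ for $r\ge0$. For $s\le-1$ put
\beq
e_s(r)=-\tfrac12\kappa(r)\chi(r-s)\;,\qquad
k_s=\frac{2i\,g\,\hat e_s}{\Sigma}\;,\qquad
\hat e_s(\omega)=\int e^{i\omega r}e_s(r)\,dr\;.
\eeq
Symmetrizing in $\omega$ and using (ii), we find
\beq
\im\langle g_r,k_s\rangle=e_s(r)\;,\qquad
\|k_s\|^2=\int\frac{d\omega}{\pi}\frac{|\hat e_s|^2}{\Sigma}
\le C\|e_s\|_{H^m}^2\le C'|s|^{-3}\;.
\eeq
The vector $k_s$ is continuous in $s$. The first identity shows that
$\Phi(k_s)$ commutes with $B(r)$ for $r\le-1$, and that $\Phi(g_s-k_s)$
commutes with $B(r)$ for $r\ge0$.

Let $\tilde U$ be the propagator of $H_A+\lambda\sigma_x\Phi(g_s-k_s)$, and
let $t\ge b\ge1$. In Duhamel's formula for $U-\tilde U$, the operator
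$\Phi(k_s)$ can be moved through $U(s,-t)$ to act on $\Psi$. Therefore
\beq
\|U(-b,-t)\Psi-\tilde U(-b,-t)\Psi\|
\le|\lambda|\int_{-\infty}^{-b}\|k_s\|\,ds\le Cb^{-1/2}\;,
\label{duhamel}
\eeq
uniformly in $t$. Since $\tilde U$ commutes with $\cN_0$, the vector
$\zeta_t=\tilde U(-b,-t)\Psi$ gives the vacuum state on $\cN_0$. For positive
$X\in\cM_0$ we have $X\le X+\sum_j\sigma_jX\sigma_j=2\operatorname{tr}X$,
where the trace is over the atom. Hence
\beq
\langle\zeta_t,X\zeta_t\rangle\le
2\langle\Omega,(\operatorname{tr}X)\,\Omega\rangle\;.
\label{dom}
\eeq

For the remaining time interval we use (\ref{paths}) for $U(0,-b)$.
Conjugation by any Weyl operator preserves $\cM_0$, because it multiplies
each Weyl generator by a phase. So
$X_\gamma=(O_\gamma\otimes W(h_\gamma))^\dagger X\,(O_\gamma\otimes
W(h_\gamma))$ is a positive element of $\cM_0$. The triangle and
Cauchy-Schwarz inequalities and (\ref{dom}) give
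\beq
\|X^{1/2}U(0,-b)\zeta_t\|^2\le2\|\mathfrak m\|\int
\langle\Omega,(\operatorname{tr}X_\gamma)\,\Omega\rangle\,
d\mathfrak m(\gamma)\equiv\ell_b(X)\;.
\eeq
The positive functional $\ell_b$ is normal and does not depend on $t$.

By stationarity of $\Omega$, $\langle\Psi,\alpha_t(X)\Psi\rangle$ is the
expectation of $X$ in $U(0,-t)\Psi$. Using (\ref{duhamel}), we obtain for
$0\le X\le1$ and $t\ge b$
\beq
\langle\Psi,\alpha_t(X)\Psi\rangle\le\ell_b(X)+2Cb^{-1/2}\;.
\eeq
Let $\varrho$ be a weak-$*$ limit point of the time averages of these states
on $\cM_0$. It is invariant, and it obeys the same bound for every $b$. If a
net $X_i$ decreases to zero, then $\lim_i\varrho(X_i)\le2Cb^{-1/2}$ for every
$b$, so the limit vanishes. Thus $\varrho$ is normal, and Theorem 1 applies.
\finish

The role of the second-order rates is now taken by an exact balance relation,
valid in both vacua. Similar identities are used for heat transport in the
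spin-boson model~\cite{SK}. Commuting an annihilation operator through $U$
gives
\beq
a(\omega)U(t,0)\Psi=-i\lambda g(\omega)\,U(t,0)
\int_0^te^{i\omega s}\sigma_x(s)\Psi\,ds\;.
\eeq
The expectation of $L_0$ at time $t$ is therefore
$\lambda^2t\int\omega S\,d\nu_t$, where
\beq
\nu_t(d\omega)=\frac{d\omega}{2\pi t}
\Big\|\int_0^te^{i\omega s}\sigma_x(s)\Psi\,ds\Big\|^2
\eeq
is a probability measure by Plancherel's theorem. This expectation stays
bounded, since $L$ is conserved and, by (\ref{heis}),
\beq
\|B^H(t)\Psi\|\le\|g\|+|\lambda|\,\|\chi\|_1\;.
\label{Bbound}
\eeq
The characteristic function of $\nu_t$ at $\tau$ is a time average of
$\langle\Psi,\sigma_x(s+\tau)\sigma_x(s)\Psi\rangle$, which tends to
$G(\tau)$ by (\ref{relax}). So $\nu_t\to\nu$ weakly, and (iii) gives
\beq
\int\omega\,S(\omega)\,\nu(d\omega)=0\;.
\label{balance}
\eeq

To relate this to the DDC separation, write
$d\langle H_A\rangle/dt=-\lambda\re\langle\dot\sigma_xB^H\rangle$ and insert
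the two terms of $B^H$. The source term contributes
$\lambda^2\int_0^t\chi(t-s)\re\langle\dot\sigma_x(t)\sigma_x(s)\rangle\,ds$.
By (\ref{relax}) and dominated convergence, this tends to
$\lambda^2\int_0^\infty\chi\re\dot G\,d\tau$. The total rate has zero time
average, since $H_A$ is bounded. Using (\ref{balance}) and $2S=\Sigma+J$, the
long-time averages of the two contributions are
\beq
\overline{\Big\langle\frac{dH_A}{dt}\Big\rangle}_{rr}
=-\frac{\lambda^2}2\int\omega J\,d\nu\;,\qquad
\overline{\Big\langle\frac{dH_A}{dt}\Big\rangle}_{vf}
=-\frac{\lambda^2}2\int\omega\Sigma\,d\nu\;.
\eeq
These have the form found in Ref.~\cite{YZ}, with the bare line at
$\pm\Delta$ replaced by the exact spectrum. The first is strictly negative,
because $\omega J>0$ for $\omega\ne0$ and $\int\omega^2d\nu>0$. At every
coupling, then, the fluctuations continually supply energy that radiation
reaction removes.

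Equation (\ref{balance}) also forces $\nu$ to have weight at positive
frequencies. So the atom is able to emit, which a dressed ground state is
not. For a quantitative bound, define
\beq
q_-=\min_{\Delta/2\le\omega\le3\Delta/2}\omega S(-\omega)>0\;,\qquad
q_+=\sup_{\omega>0}\omega S(\omega)<\infty\;.
\eeq
The sum rules give $\int(\omega+\Delta)^2d\nu=4\Delta^2P$. By Chebyshev's
inequality, $\nu(\omega>0)\le4P$ and $\nu(|\omega+\Delta|>\Delta/2)\le16P$.
Inserting these in (\ref{balance}) gives $0\le4Pq_+-(1-16P)q_-$, that is,
\beq
P\ge\frac{q_-}{4q_++16q_-}>0\;.
\label{lower}
\eeq
The right side does not contain $\lambda$. In the Unruh vacuum $q_-$ is the
minimum of $\omega nJ_{\rm up}$ near the transition, so the bound is due to
the outgoing Hawking radiation.

We can now take the weak-coupling limit of the exact steady state. By
(\ref{heis}),
$\ddot\sigma_x+\Delta^2\sigma_x=2\lambda\Delta\,\sigma_zB^H$. Smear this with
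a real test function $k(s-t)$, apply it to $\Psi$, and let $t\to\infty$ using
(\ref{relax}) and (\ref{Bbound}). Letting $k$ approach a delta function,
Fatou's lemma gives
\beq
\int(\omega^2-\Delta^2)^2\,d\nu\le
4\lambda^2\Delta^2\big(\|g\|+|\lambda|\,\|\chi\|_1\big)^2\;.
\eeq
As $\lambda\to0$, every weak limit of $\nu$ is thus supported at $\pm\Delta$.
Its weights are fixed by (\ref{balance}), and (\ref{sum}) identifies the
weight at $+\Delta$ with the limit of $P$. Therefore
\beq
\lim_{\lambda\to0}P=\frac{S(-\Delta)}{\Sigma(\Delta)}=
\begin{cases}
(e^{\beta\Delta}+1)^{-1}&\text{(Hartle-Hawking)},\\[4pt]
\dfrac{nJ_{\rm up}}{J+2nJ_{\rm up}}\bigg|_{\omega=\Delta}&\text{(Unruh)}.
\end{cases}
\eeq
In 1+1 dimensions the Unruh value is $\frac12e^{-\beta\Delta}$. This is the
population at which the excitation and de-excitation rates of Ref.~\cite{YZ},
proportional to $n/2$ and $1+n/2$, balance.

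Finally, in 1+1 dimensions the Unruh vacuum can be replaced by an actual
collapse. Write $u=t-x$ and $v=t+x$. Let a null shell fall in along $v=0$,
with a reflecting boundary at $r=0$ and the field in its in-vacuum. Switch on
the atom, in any state, once the shell has passed it. From then on it couples
only to the currents $\partial_v\phi$ with $v>v_0>0$ and $\partial_u\phi$
with $u>u_0$.

In the in-vacuum, both currents come from a single chiral current in its
vacuum state. They occupy the intervals $(v_0,\infty)$ and $(v_1,-4M)$, the
latter after reflection. Matching across the shell shows that the ray
incoming at $v\in(v_1,-4M)$ leaves with Kruskal coordinate
\beq
\bar u=-4Me^{-u/4M}=(v+4M)\,e^{-v/4M}\;.
\eeq
This map is a diffeomorphism on a neighborhood of $[v_1,-4M]$. The two
intervals have disjoint closures on the compactified line. By the split
property~\cite{MTW}, the vacuum on their union is normal with respect to the
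product of the two vacua. Diffeomorphisms of the circle are unitarily
implemented for the chiral current~\cite{Segal}. So the vacuum on
$(v_1,-4M)$ is normal with respect to the vacuum defined by $\bar u$.

The collapse state on $\cN_0$ is therefore normal with respect to the Unruh
vacuum. For $t\ge0$ the evolution of the atom involves only $\cM_0$, so
Theorem 3 applies. The atom reaches exactly the Unruh steady state, at any
coupling.

\paragraph{Summary.}
We have shown that the link between Hawking radiation and spontaneous
excitation holds beyond perturbation theory. For every nonzero coupling, a
static two-level atom outside a 1+1 or 3+1 dimensional Schwarzschild black
hole loses all memory of its preparation. In the Hartle-Hawking vacuum it
comes to equilibrium at the Hawking temperature and obeys (\ref{HHbound}). In
the Unruh vacuum it reaches a unique steady state obeying (\ref{balance}) and
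(\ref{lower}). In 1+1 dimensions the collapse of a shell leads to this same
state.

Theorems 1 and 3 apply to any stationary Gaussian environment satisfying (i)
and (ii). Unlike the weak-coupling theorems, they need coupling to all
frequencies and give no rate of convergence. We have kept the background
fixed and the size of the atom nonzero, and we have not proved the collapse
statement in 3+1 dimensions.

\end{document}
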